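\documentclass[twoside,12pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb,mathptmx}

\theoremstyle{plain}
\newtheorem{Theorem}{\sc Theorem}[section]
\newtheorem{Corollary}[Theorem]{\sc Corollary}
\newtheorem{Proposition}[Theorem]{\sc Proposition}
\newtheorem{Lemma}[Theorem]{\sc Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\ch}{\mathop{\rm ch}\nolimits}
\newcommand{\rk}{\mathop{\rm rk}\nolimits}

\begin{document}

\title{Rank of depth three identities in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
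\maketitle

\begin{abstract}
We determine the best bound, valid over all fields, for the rank of a simple
minimal identity between $k$ products of $d$ linear forms. It has order
$k\log d$ for large $d$, and in characteristic $2$ it is attained for all $k$
and $d$. This closes the gap of a factor $k$ left by Saxena and Seshadhri.
Using Harder--Narasimhan filtrations of vector bundles on the projective plane,
we also show that in characteristic $p\ge (25k)^6$ the largest rank has order
$k(1+\log d/\log p)$ for all $d\ge k-2$.
\end{abstract}

\section*{Introduction}

This paper concerns polynomial identities $T_1+\dots+T_k=0$ in which every
$T_i$ is a product of $d$ linear forms. Such an identity is called simple if
the $T_i$ have no common factor, and minimal if no proper subsum vanishes. Its
rank is the dimension of the space spanned by all the linear factors. The
problem of bounding the rank of simple minimal identities was raised by Dvir
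and Shpilka \cite{DS} in their study of arithmetic circuits of depth three.

We prove that over any field the rank $r$ satisfies
$$r\le (m+1)(k-2)+\frac{d}{2^m}\qquad\hbox{for every integer } m\ge 0$$
(see Theorem \ref{main}). For $d\ge k-2$ this gives
$$r\le (k-2)\Bigl(2+\log_2\frac{d}{k-2}\Bigr).$$
In characteristic $2$ the integer part of the minimum over $m$ is attained, for
every $k$ and $d$, by an identity of degree at most $d$. So the problem is
solved exactly in that characteristic, and up to a constant factor in every
fixed positive characteristic. In our upper bounds $k-2$ can be replaced by the
transcendence degree of the field generated by the ratios $T_i/T_1$.

The proof uses a fibre of the rational map $(T_1:\dots:T_k)$. We cut the
closure of this fibre successively by hyperplanes of the identity. Each cut
lowers the dimension by one, but it forces two new independent linear factors
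to vanish. So the process must stop after at most $k-2$ steps, and it ends with
a small subspace modulo which the remaining factors of all the terms agree.

In large characteristic the logarithm disappears. We show that $r\le 16(k-2)$
if $p>(25k)^3d$. More generally, for $p\ge(25k)^6$ we have
$r\le (k-2)(16+28\log_pd)$, which is optimal up to an absolute constant when
$d\ge k-2$ (see Theorem \ref{main-p} and Corollary \ref{sharp-p}). Here we
attach to a configuration of points a vector bundle on $\PP^2$, whose second
Chern character counts collinear triples. Differentiation shows that a large
gap in its Harder--Narasimhan filtration comes from a constant subspace, and
then Bogomolov's inequality bounds the number of triples. We do not settle the
range $2<p<(25k)^6$ completely: there our upper and lower bounds can differ by
a factor of order $\log p$.

\medskip

Dvir and Shpilka proved the bound $2^{O(k^2)}(\log d)^{k-2}$ and conjectured
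that $d$ can be removed from it. Kayal and Saxena \cite{KS} showed that this
fails in positive characteristic. Saxena and Seshadhri obtained the bound
$O(k^3\log d)$ and examples of rank $\Omega(k\log d)$ in \cite{SS1}. In
\cite{SS2} they improved the bound to $3k^2\log_2(2d)$, which is the best one
known to us over an arbitrary field. Over the real numbers a bound independent
of $d$ was found by Kayal and Saraf \cite{KSa} and lowered to $3k^2$ in
\cite{SS2}. The case $k=3$ over the complex numbers was also studied by Pereira
and Yuzvinsky \cite{PY}.

We take from \cite{SS2} the notion of a nucleus and the plan of reducing to a
problem of Sylvester--Gallai type. The nucleus constructed there has dimension
$O(k^2)$, whereas ours has dimension at most $2(k-2)$. The counting in Lemma
\ref{doubling} is due to Nelson and Norin \cite{NN}. Proposition
\ref{inequality} replaces the Hermitian estimates of \cite{BDWY} and
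\cite{DSW}. Over the complex numbers, inequalities of this kind were obtained
from the parabolic Bogomolov inequality by Panov \cite{Pa} and by de Borbon and
Panov \cite{BP}. The use of a connection and Frobenius descent to bound
instability is standard (see, e.g., \cite{SB} and \cite[Section 2]{La}).
Differentiation also underlies Lewko's recent incidence theorem in arbitrary
characteristic \cite{Le}. Apart from standard facts of algebraic geometry, we
prove everything that we use.

\subsection{Notation}

We fix a field $\FF$ of characteristic $p\ge 0$. Field extensions preserve
rank, simplicity and minimality, so we assume that $\FF$ is algebraically
closed. All our examples are defined over the prime field.

An \emph{identity with $k$ terms of degree $d$}, where $k\ge3$ and $d\ge1$, is
a sequence $T_1,\dots,T_k$ of non-zero products of $d$ linear forms such that
$\sum T_i=0$, the $T_i$ have no common factor, and $\sum_{i\in I}T_i\ne0$ for
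every non-empty proper subset $I\subset\{1,\dots,k\}$. Thus from now on all
identities are simple and minimal. Identities between products of affine forms
reduce to these by homogenization.

\medskip

The \emph{slope} of a torsion free sheaf $\cA$ on $\PP^2$ is
$\mu(\cA)=\deg\cA/\rk\cA$. We write $\mu_{\max}(\cA)$ and $\mu_{\min}(\cA)$ for
the largest and the smallest slope in its Harder--Narasimhan filtration. We
identify $\ch_2$ with a rational number.

\section{Configurations of points}

In this section we collect the combinatorial facts needed later.

\subsection{Elementary flats}

A \emph{configuration} is a finite set $E$ of one-dimensional subspaces, called
\emph{points}, which span a vector space $V$. We set $\dim E=\dim V$. A
\emph{flat} is a subspace spanned by some of the points, and a \emph{line} is a
flat of dimension $2$. A flat is \emph{elementary} if the number of points in
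it equals its dimension. An elementary line is called \emph{ordinary}.

If $G$ is a flat then the images of the points not contained in $G$ form a
configuration $E/G$ in $V/G$. Different points of $E$ can give the same point
of $E/G$.

\begin{Definition}
Let $\tau$ be a positive integer. We say that $E$ is \emph{$\tau$-closed} if
for every flat $G$, including $G=0$, all elementary flats of $E/G$ have
dimension at most $\tau$.
\end{Definition}

Clearly, this property passes from $E$ to $E/G$. The next lemma is a form of
the main theorem of \cite{NN}.

\begin{Lemma}\label{doubling}
If $E$ is $\tau$-closed and has $n$ points then for every integer $m\ge0$
$$\dim E\le (m-1)\tau+\frac{n+\tau}{2^m}.$$
\end{Lemma}

\begin{proof}
For $m=0$ this says that $\dim E\le n$. Assume that the assertion holds for
$m$. Let $G$ be a maximal elementary flat and let $s=\dim G\le\tau$. Every
point of $E/G$ comes from at least two points of $E$, since otherwise we could
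enlarge $G$. So $E/G$ has at most $(n-s)/2$ points and
$$\dim E\le s+(m-1)\tau+\frac{n-s+2\tau}{2^{m+1}}
= m\tau+\frac{n+\tau}{2^{m+1}}-(\tau-s)\Bigl(1-\frac1{2^{m+1}}\Bigr).$$
This proves the assertion for $m+1$.
\end{proof}

\subsection{Harder--Narasimhan weights}\label{weights}

In this subsection $E$ is a finite family of points spanning $V$, in which
repetitions are allowed. For a subspace $W$ let $|W|$ be the number of members
of $E$ contained in $W$. We have $|W+W'|+|W\cap W'|\ge|W|+|W'|$, so the usual
construction gives a filtration $0=V_0\subset V_1\subset\dots\subset V_h=V$ by
flats such that the numbers
$$\lambda_a=\frac{|V_a|-|V_{a-1}|}{\dim V_a/V_{a-1}}$$
are positive and strictly decreasing, and
\begin{equation}\label{graded}
|W|-|V_{a-1}|\le\lambda_a\dim W/V_{a-1}\qquad\hbox{for }V_{a-1}\subset W\subset V_a.
\end{equation}
We set $w_E(e)=1/\lambda_a$ if $e$ lies in $V_a$ but not in $V_{a-1}$. In
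matroid theory these weights form the lexicographically optimal base (see
\cite{Fu}).

For any weight function $w$ and a set of points $X$, we write $w(X)$ for the
sum of the weights over $X$. For a subspace $W$, we write $w(W)$ for the sum
over the members of $E$ contained in $W$. Applying (\ref{graded}) to the
subspaces $(W\cap V_a)+V_{a-1}$ we get
\begin{equation}\label{semistable}
w_E(W)\le\dim W\quad\hbox{for all }W,\qquad\hbox{and}\qquad w_E(V)=\dim V.
\end{equation}
In the same way, for $\lambda>0$ the function
$f_\lambda(W)=|W|-\lambda\dim W$ has a largest maximizer $D(\lambda)$, equal to
the last $V_a$ with $\lambda_a\ge\lambda$ (or to $0$ if there is none). So
$w_E(e)\le1/\lambda$ if and only if $e\subset D(\lambda)$.

\begin{Lemma}\label{monotone}
\begin{enumerate}
\item If $E'\subset E$ is a subfamily spanning $V$ then $w_{E'}\ge w_E$ on $E'$.
\item Assume that the point $x$ occurs in $E$ exactly once. Let $\bar E$ be the
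family of images in $V/x$ of the other members of $E$, with repetitions kept.
Then $w_{\bar E}(\bar e)\le w_E(e)$ for all $e\ne x$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Fix $\lambda$ and write $f=f_\lambda$ and $D=D(\lambda)$. Let $f'$ and $D'$ be
the corresponding objects for $E'$. Since $f-f'$ is non-decreasing, we have
$$f(D+D')-f(D)\ge f'(D+D')-f'(D)\ge f'(D')-f'(D\cap D')\ge0.$$
So $D'\subset D$, which proves (1).

In (2), the preimage $\bar D\subset V$ of the subspace attached to $\bar E$ and
$\lambda$ is the largest maximizer of $f$ among the subspaces containing $x$.
We have $f(D+\bar D)-f(\bar D)\ge f(D)-f(D\cap\bar D)\ge0$, and hence
$D\subset\bar D$.
\end{proof}

\section{Nuclei of identities}

Throughout this section $T_1,\dots,T_k$ is an identity of degree $d$. We denote
by $E$ the configuration formed by its linear factors and by $V$ their span, so
the rank is $r=\dim V$. We treat the $T_i$ as functions on the affine space
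$V^*$.

Let $\TT=(\FF^*)^k/\FF^*$ and let $U\subset V^*$ be the open set on which no
$T_i$ vanishes. Let $Y\subset\TT$ be the closure of the image of
$$\Phi=(T_1:\dots:T_k):U\to\TT,$$
and set $\tau=\dim Y$. This is the transcendence degree of
$\FF(T_2/T_1,\dots,T_k/T_1)$. The variety $Y$ lies in the hyperplane
$\sum z_i=0$ and the $T_i$ are not all proportional, so $1\le\tau\le k-2$.

A point of $\TT$ is called \emph{non-degenerate} if no non-empty proper subsum
of its coordinates vanishes. By minimality, $\Phi(x)$ is non-degenerate for a
general $x\in U$.

\subsection{Balanced flats}

For a flat $G$ let $d_i(G)$ be the number of linear factors of $T_i$ lying in
$G$, counted with multiplicities. We say that $G$ is \emph{balanced} if
$d_i(G)$ does not depend on $i$, and then we denote this number by $d(G)$. For
$x\in V^*$ let $G_x$ be the flat spanned by the points of $E$ that vanish at
$x$.

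Let us fix a non-degenerate point $y=(y_1:\dots:y_k)\in\Phi(U)$ and an
irreducible component $Z$ of $\Phi^{-1}(y)$. Its closure $\bar Z\subset V^*$ is
a cone of codimension at most $\tau$. For every $x\in\bar Z$ there is a formal
arc $\gamma\in V^*\otimes\FF[[t]]$ with $\gamma(0)=x$, whose generic point lies
in $Z$. For such an arc there is a non-zero $h\in\FF[[t]]$ with
\begin{equation}\label{arc}
T_i(\gamma)=y_ih\qquad\hbox{for }i=1,\dots,k.
\end{equation}

\begin{Lemma}\label{balanced}
For every $x\in\bar Z$ the flat $G_x$ is balanced.
\end{Lemma}

\begin{proof}
Set $G=G_x$ and choose a decomposition $V=G\oplus G'$. Write
$\gamma=\gamma_1+\gamma_2$ according to the dual decomposition, so that
$\gamma_1(0)=0$. Let $s$ be a new variable and let
$\gamma_s=s\gamma_1+\gamma_2$.

If a linear factor $l$ lies in $G$ then $l(\gamma_s)=s\,l(\gamma)$. If it does
not then $l(x)\ne0$, and $l(\gamma_s)/l(\gamma)\in1+t\,\FF[s][[t]]$. So by
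(\ref{arc})
$$T_i(\gamma_s)\in y_i\,h\,s^{d_i(G)}\bigl(1+t\,\FF[s][[t]]\bigr).$$
Summing over $i$, dividing by $h$ and setting $t=0$ we get
$\sum_i y_is^{d_i(G)}=0$ in $\FF[s]$. Since $y$ is non-degenerate, all the
exponents are equal.
\end{proof}

\subsection{Construction of a nucleus}

Let $N$ be a flat such that $N$ and all the flats $N+e$, $e\in E$, are
balanced. Then each point of $E/N$ accounts for the same positive number of
factors in every $T_i$. In particular,
\begin{equation}\label{directions}
\#(E/N)\le d-d(N).
\end{equation}
Let us choose linear forms representing the points of $E$ outside $N$, so that
forms giving the same point of $E/N$ are congruent modulo $N$. Then
$$T_i=K_iQ_i,$$
where $K_i\in S^{d(N)}N$ and $Q_i$ is a product of the chosen forms. The $Q_i$
all have the same non-zero image in the symmetric algebra of $V/N$. Another
choice of forms multiplies all the $K_i$ by the same constant.

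\begin{Definition}
A flat $N$ as above is called a \emph{nucleus} if $\sum_{i\in I}K_i\ne0$ for
every non-empty proper subset $I\subset\{1,\dots,k\}$.
\end{Definition}

\begin{Proposition}\label{nucleus}
There exist a nucleus $N$ and an integer $0\le j\le\tau$ such that
$\dim N\le\tau+j$ and $d(N)\ge j$.
\end{Proposition}

\begin{proof}
We construct irreducible closed cones $\bar Z=W_0\supset W_1\supset\dots$ such
that $W_j$ has codimension at most $\tau+j$ in $V^*$. Let $N_j$ be the flat
spanned by the points of $E$ vanishing on $W_j$. Then $\dim N_j\le\tau+j$. We
have $N_j=G_x$ for a general $x\in W_j$, so $N_j$ is balanced by Lemma
\ref{balanced}.

Assume that $W_j$ has been constructed and that $N_j+e$ is not balanced for
some $e\in E$. The hyperplane $e=0$ does not contain $W_j$, and it meets $W_j$
at the origin. We take for $W_{j+1}$ an irreducible component of the
intersection. It is a cone of codimension one in $W_j$. The flat $N_{j+1}$ is
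balanced and contains $N_j+e$, so it must be strictly larger than $N_j+e$.
Hence
$$\dim N_{j+1}\ge\dim N_j+2\qquad\hbox{and}\qquad d(N_{j+1})\ge d(N_j)+1.$$
Therefore $2j\le\dim N_j\le\tau+j$, and the construction stops at some
$j\le\tau$. For this $j$ the flat $N=N_j$ satisfies the required inequalities,
and all the flats $N+e$ are balanced.

It remains to check the condition on subsums. Take $x\in W_j$ with $G_x=N$ and
an arc $\gamma$ through $x$ as in (\ref{arc}). The values $Q_i(x)$ are equal to
one non-zero constant $c$, so
$$K_i(\gamma)\in c^{-1}y_ih\,\bigl(1+t\,\FF[[t]]\bigr).$$
Thus $\sum_{i\in I}K_i=0$ implies $\sum_{i\in I}y_i=0$, which is impossible for
a non-empty proper subset $I$.
\end{proof}

\subsection{Quotient by a nucleus}

\begin{Proposition}\label{closed}
If $N$ is a nucleus then the configuration $E/N$ is $\tau$-closed.
\end{Proposition}

\begin{proof}
Let $N\subset G\subset H$ be flats such that $H/G$ is an elementary flat of
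$E/G$, and let $l_1,\dots,l_s$ be linear factors of the identity representing
its points. We need to show that $s\le\tau$. Let us write
$$Q_i=A_i\,B_{i1}\cdots B_{is}\,C_i,$$
where $A_i$ collects the factors in $G$, $B_{ij}$ collects those in $G+\FF l_j$
but not in $G$, and $C_i$ collects those outside $H$. Each of these groups
consists of all the factors lying over some set of points of $E/N$. So the
images of $A_i$, $B_{ij}$ and $C_i$ modulo $N$ are non-zero and independent of
$i$.

Set $L_i=K_iA_i$. With respect to the filtration by powers of the ideal
generated by $N$, the initial form of $L_i$ is $K_i$ times the common image of
the $A_i$. So no non-empty proper subsum of the $L_i$ vanishes.

Choose a complement to $H$ in $V$ and write points of $V^*$ as
$(\xi,t_1,\dots,t_s,\eta)$, where $\xi\in G^*$ and $t_j$ is the value of $l_j$.
Then $L_i$ depends only on $\xi$, and $B_{ij}$ only on $\xi$ and $t_j$. For a
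general $\eta$ the values $C_i(0,0,\eta)$ are equal and non-zero. So letting
$\varepsilon\to0$ in $\Phi(\varepsilon\xi,\varepsilon t,\eta)$ we see that
\begin{equation}\label{limit}
\Bigl(L_i(\xi)\prod_{j=1}^sB_{ij}(\xi,t_j)\Bigr)_{1\le i\le k}\in Y
\end{equation}
whenever all these coordinates are non-zero.

For each $j$ the polynomials $B_{1j},\dots,B_{kj}$ have the same degree and the
same constant leading coefficient in $t_j$. They are not all equal, as
otherwise $l_j$ would divide every $T_i$. Let us fix a general $\xi$. Then
$z=(L_i(\xi))_i$ is a non-degenerate point of $\TT$, and for each $j$ the
closure in $\TT$ of the image of $t_j\mapsto(B_{ij}(\xi,t_j))_i$ is an
irreducible curve $\Gamma_j$. This curve contains the unit of $\TT$, which
corresponds to $t_j=\infty$.

Let $Y_j$ be the closure of $z\,\Gamma_1\cdots\Gamma_j$ in $\TT$. These
varieties are irreducible, and by (\ref{limit}) we have
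$$\{z\}=Y_0\subset Y_1\subset\dots\subset Y_s\subset Y.$$
Suppose that $Y_{j-1}=Y_j$ and take $g\in\Gamma_j$ different from the unit.
Then $gY_{j-1}\subset Y_{j-1}$, so $zg^n\in Y$ for all $n\ge0$. This means that
$\sum_iz_ig_i^n=0$ for all $n\ge0$. By Vandermonde's determinant, the sum of
the $z_i$ over $\{i:g_i=g_1\}$ vanishes. This set is a proper subset, which
contradicts non-degeneracy of $z$. So all the inclusions $Y_{j-1}\subset Y_j$
are strict and $s\le\dim Y=\tau$.
\end{proof}

\section{Vector bundles associated to configurations}

The results of this section are used only in Subsection \ref{large}. Here $E$
is an arbitrary non-empty configuration of $n$ points spanning a space $V$ of
dimension $\rho$.

\subsection{Chern character}

Let $w$ be a non-negative weight function on $E$ such that $w(W)\le\dim W$ for
all subspaces $W\subset V$. Let us fix a positive integer $M$ and set
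$a_e=\lfloor Mw(e)\rfloor$. In particular, $\sum a_e\le M\rho$.

Let $R=\FF[x_0,x_1,x_2]$. Choose a generator $v_e$ of each point $e$ and a
general linear map $V\to R_1$, and let $l_e$ be the image of $v_e$. The forms
$l_e$ define distinct lines in $\PP^2$, and three of them are concurrent if and
only if the corresponding points of $E$ are collinear. So intersection points
of these lines correspond to lines $L$ of the configuration $E$.

We define sheaves $\cG$ and $\cQ$ on $\PP^2$ by the exact sequence
$$0\to\cG\to V^*\otimes\cO\to\bigoplus_{e\in E}\cO/(l_e^{a_e})\to\cQ\to0,$$
in which the middle map sends $\varphi$ to $(\varphi(v_e))_e$. The sheaf $\cQ$
is supported at the intersection points. Let $q_L$ be its length at the point
corresponding to $L$. Then
\begin{equation}\label{chern}
\deg\cG=-\sum_e a_e,\qquad 2\ch_2(\cG)=\sum_e a_e^2+2\sum_Lq_L.
\end{equation}

\begin{Lemma}\label{local}
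For every line $L$ of $E$ we have
$2q_L\ge\frac12\bigl(\sum_{e\subset L}a_e\bigr)^2-\sum_{e\subset L}a_e^2$.
\end{Lemma}

\begin{proof}
Choose affine coordinates centred at the intersection point and let $R'$ be the
polynomial ring in these two coordinates. Then $q_L$ is the length of the
cokernel of the graded map
$L^*\otimes R'\to\bigoplus_{e\subset L}R'/(l_e^{a_e})$. The kernel is a graded
reflexive module of rank $2$, so it is free on generators of some degrees
$b_1,b_2$. The Hilbert series of the cokernel is
$$\frac{t^{b_1}+t^{b_2}-2+\sum_{e\subset L}(1-t^{a_e})}{(1-t)^2}.$$
It is a polynomial, so $b_1+b_2=\sum_{e\subset L}a_e$. Evaluating it at $t=1$
gives $2q_L=b_1^2+b_2^2-\sum_{e\subset L}a_e^2$. Now use
$b_1^2+b_2^2\ge\frac12(b_1+b_2)^2$.
\end{proof}

\subsection{Instability and Bogomolov's inequality}

\begin{Lemma}\label{instability}
If $p=0$ or $p>M\rho$ then
$0\ge\mu_{\max}(\cG)\ge\mu_{\min}(\cG)\ge-M-\rho n$.
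\end{Lemma}

\begin{proof}
The first inequality holds as $\cG$ is a subsheaf of a trivial bundle. Let
$\cS$ be a non-zero proper step of the Harder--Narasimhan filtration of $\cG$
such that
\begin{equation}\label{gap}
\mu_{\min}(\cS)>\mu_{\max}(\cG/\cS)+n-1.
\end{equation}
We claim that $\mu(\cG/\cS)\ge-M$.

The graded module of $\cG$ consists of all $\varphi\in V^*\otimes R$ such that
$l_e^{a_e}$ divides $\varphi(v_e)$ for every $e$. It is preserved by the three
operators $(\prod_el_e)\,\partial/\partial x_i$, which raise the degree by
$n-1$. By Leibniz's rule they induce $\cO$-linear maps
$\cS\to(\cG/\cS)(n-1)$, and these maps vanish by (\ref{gap}). So the subspace
of $V^*\otimes\FF(x_0,x_1,x_2)$ spanned by $\cS$ is preserved by all the
partial derivatives.

Consider the reduced echelon basis of this subspace. The derivative of a basis
vector lies in the subspace and vanishes in the pivot positions, so it is zero.
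Hence the entries of the basis, which are rational functions on $\PP^2$, are
constant if $p=0$ and are $p$-th powers if $p>0$. Let $\tilde\cS$ be the
saturation of $\cS$ in $V^*\otimes\cO$. If $p>0$ then the Pl\"ucker coordinates
of $\tilde\cS$ are the $p$-th powers of coprime forms of some degree $\delta$,
and $\deg\tilde\cS=-p\delta$. But $\deg\cG/\cS\le0$, so
$$\deg\tilde\cS\ge\deg\cS\ge\deg\cG\ge-M\rho>-p$$
and $\delta=0$. So in all cases $\tilde\cS=W^\perp\otimes\cO$ for some subspace
$W\subset V$. Then $\deg\cS=-\sum_{e\not\subset W}a_e$, the sheaf $\cG/\cS$ has
rank $\dim W$, and
$$\deg\cG/\cS=-\sum_{e\subset W}a_e\ge-Mw(W)\ge-M\dim W.$$
This proves the claim.

Now let $\cS$ be the last step satisfying (\ref{gap}), or $\cS=0$ if there is
no such step. In both cases $\mu_{\max}(\cG/\cS)\ge\mu(\cG/\cS)\ge-M$.
Consecutive Harder--Narasimhan slopes of $\cG/\cS$ differ by at most $n-1$, and
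there are at most $\rho$ of them. This gives the last inequality.
\end{proof}

For a line $L$ of $E$ let us set
$$g(L)=\frac12w(L)^2-\sum_{e\subset L}w(e)^2.$$

\begin{Proposition}\label{inequality}
If $p=0$ or $p>M\rho$ then
$$\sum_Lg(L)\le\rho+\frac{n\rho(\rho+2)}{M},$$
where the sum is over the lines that are not ordinary.
\end{Proposition}

\begin{proof}
Let us recall that Bogomolov's inequality on $\PP^2$ holds in every
characteristic. Indeed, a slope stable torsion free sheaf $\cA$ is simple, and
$\mathop{\rm Ext}^2(\cA,\cA)=0$ by Serre duality. So by Riemann--Roch
$$(\rk\cA)^2+2\rk\cA\cdot\ch_2(\cA)-(\deg\cA)^2=\chi(\cA,\cA)\le1,$$
and hence $2\ch_2(\cA)\le\rk\cA\cdot\mu(\cA)^2$.

Refine the Harder--Narasimhan filtration of $\cG$ so that the quotients are
slope stable and torsion free, of ranks $r_j$ and slopes $\mu_j$. By Lemma
\ref{instability}
$$2\ch_2(\cG)\le\sum_jr_j\mu_j^2\le(M+\rho n)\,|\deg\cG|\le(M+\rho n)M\rho.$$
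Let $n_L$ be the number of points on $L$. The sum $\sum_{e\subset L}a_e$ is
non-negative and at least $Mw(L)-n_L$, so its square is at least
$M^2w(L)^2-2Mn_Lw(L)$. Therefore Lemma \ref{local} gives
$$2q_L\ge M^2g(L)-Mn_Lw(L).$$
For a fixed point $e$ we have
$\sum_{L\supset e}n_L\le2\sum_{L\supset e}(n_L-1)\le2n$, so
$\sum_Ln_Lw(L)\le2n\rho$. Using (\ref{chern}), and $q_L\ge0$ for the ordinary
lines, we get
$$M^2\sum_Lg(L)-2Mn\rho\le(M+\rho n)M\rho,$$
which is the required inequality.
\end{proof}

\subsection{Elementary flats in large characteristic}

For a point $x\in E$ let $\Sigma(x)$ be the set of points $y\ne x$ such that
the line $x+y$ is not ordinary.

\begin{Corollary}\label{pairs}
If $p=0$ or $p>4n\rho(\rho+2)$ then the weights $w=w_E$ of Subsection
\ref{weights} satisfy
$$\sum_{x\in E}w(x)\,w(\Sigma(x))\le6\rho.$$
\end{Corollary}

\begin{proof}
By (\ref{semistable}) we can apply Proposition \ref{inequality} with
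$M=4n(\rho+2)$. This gives $4\sum_Lg(L)\le5\rho$.

Let $L$ be a line with at least three points and let $\alpha=1/\lambda_a$ be
the largest weight on it. The points of smaller weight lie in $V_{a-1}$, which
does not contain $L$. So there is at most one such point. Let $\beta<\alpha$ be
its weight, with $\beta=0$ if there is none, and let $m\ge2$ be the number of
points of weight $\alpha$. The contribution of $L$ to our sum is
$m(m-1)\alpha^2+2m\alpha\beta$, whereas
$$4g(L)=2m(m-2)\alpha^2+4m\alpha\beta-2\beta^2
\ge2m(m-2)\alpha^2+2m\alpha\beta.$$
If $m\ge3$ then the contribution is at most $4g(L)$.

If $m=2$ then $4g(L)$ covers everything except the two ordered pairs $(x,y)$ of
points of weight $\alpha$. In this case $L$ meets $V_{a-1}$, so $y$ lies in
$V_{a-1}+x$ but not in $V_{a-1}$. For a fixed $x$ the total weight of all such
$y$ is at most $1$ by (\ref{graded}). So the remaining pairs contribute at most
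$w(V)=\rho$ altogether.
\end{proof}

As in \cite{BDWY}, we pass from lines to higher-dimensional flats by repeated
projection from a point. Lemma \ref{monotone} allows us to do this with a
bounded loss at each step.

\begin{Proposition}\label{elementary}
If $p=0$ or $p>4n\rho(\rho+2)$ then $E$ has an elementary flat of dimension at
least $\rho/14$.
\end{Proposition}

\begin{proof}
We construct elementary flats $0=G_0\subset G_1\subset\dots$ with
$\dim G_t=t$. Let $E_t=E/G_t$ and $w_t=w_{E_t}$. Let $X_t\subset E_t$ be the
set of points that come from exactly one point of $E$, and set $u_t=w_t(X_t)$.
Then $u_0=\rho$ and $u_t\le\rho$.

Assume that $u_t>0$. Corollary \ref{pairs} applied to $E_t$ shows that there is
$x\in X_t$ with $w_t(\Sigma(x))\le6\rho/u_t$, where $\Sigma(x)$ is formed in
$E_t$. Let $G_{t+1}$ be the preimage of $x$ in $V$. It is elementary because
$x\in X_t$. The set $X'=X_t\setminus(\Sigma(x)\cup\{x\})$ maps injectively into
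$X_{t+1}$.

Let $\bar E$ be the family of images of $E_t\setminus\{x\}$ in $V/G_{t+1}$,
with repetitions kept. By Lemma \ref{monotone}(2), no weight increases when we
pass from $E_t\setminus\{x\}$ to $\bar E$. By (\ref{semistable}) the total
weight drops by $1-w_t(x)$. So $w_{\bar E}(X')\ge w_t(X')-1+w_t(x)$. We obtain
$E_{t+1}$ from $\bar E$ by deleting repetitions, so Lemma \ref{monotone}(1)
gives
$$u_{t+1}\ge w_{\bar E}(X')\ge u_t-\frac{6\rho}{u_t}-1.$$
Since $u_{t+1}\ge0$, this implies that
$u_{t+1}^2\ge u_t^2-12\rho-2u_t\ge u_t^2-14\rho$. Therefore
$u_t^2\ge\rho(\rho-14t)$, and we can construct $G_{t+1}$ as long as
$t<\rho/14$.
\end{proof}

\begin{Corollary}\label{closed-p}
Let $E$ be $\tau$-closed and assume that $b=p/(25\tau)^3>1$. Then
$$\dim E\le14\tau\bigl(1+\lfloor\log_bn\rfloor\bigr).$$
\end{Corollary}

\begin{proof}
We use induction on $\dim E$ and we can assume that $\dim E\ge\sigma:=14\tau+1$.
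We claim that there is a flat $G$ with $\dim G\le14\tau$ such that every point
of $E/G$ comes from at least $b$ points of $E$.

If not, then starting from $0$ we can enlarge a flat $\sigma$ times, each time
raising its dimension by one and adding fewer than $b$ points. This gives a
flat $H$ of dimension $\sigma$ with $n'<\sigma b$ points. We have
$$4n'\sigma(\sigma+2)<4\sigma^2(\sigma+2)\,b\le15300\,\tau^3b<p.$$
By Proposition \ref{elementary}, $H$ contains an elementary flat of dimension
at least $\sigma/14>\tau$, which is a contradiction.

For $G$ as in the claim, $E/G$ is non-empty and $\tau$-closed, and it has at
most $n/b$ points. As $b>1$, we have $G\ne0$. So the induction hypothesis gives
$\dim E/G\le14\tau\lfloor\log_bn\rfloor$, and the assertion follows.
\end{proof}

\section{Bounds on the rank}

\subsection{Identities of large rank}

The following examples are versions of those in \cite{KS} and \cite{SS1}.

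\begin{Example}\label{example}
Let $p>0$ and let $m_1,\dots,m_s$ be non-negative integers, where $s\ge1$. For
each $j$ take independent variables $x_j,y_j,z_{j1},\dots,z_{jm_j}$ and set
$$A_j(t)=\prod_{v\in\FF_pz_{j1}+\dots+\FF_pz_{jm_j}}(t+v).$$
This polynomial is additive in $t$. So $X_j=A_j(x_j)$, $Y_j=A_j(y_j)$ and
$Z_j=A_j(x_j+y_j)$ satisfy $Z_j=X_j+Y_j$, and by telescoping
$$Z_1\cdots Z_s=Y_1\cdots Y_s+\sum_{j=1}^sZ_1\cdots Z_{j-1}\,X_j\,Y_{j+1}\cdots Y_s.$$
The products $Z_1\cdots Z_s$ and $Y_1\cdots Y_s$ are coprime. The terms on the
right are linearly independent, since the $j$-th term of the sum is the first
one to involve $x_j$. So we get an identity with $s+2$ terms, of degree
$\sum_jp^{m_j}$ and of rank $\sum_j(m_j+2)$.
\end{Example}

\begin{Example}\label{example2}
If all $m_j$ are zero then the above construction works over any field. Let
$d\le k-2$, take $s=d$, and substitute for $x_1$ a sum of $k-1-d$ new
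variables. Expanding the term $x_1y_2\cdots y_d$ we obtain an identity with $k$
terms, of degree $d$ and of rank $d+k-2$.
\end{Example}

\subsection{Arbitrary characteristic}

Let us recall that the transcendence degree $\tau$ of an identity with $k$
terms satisfies $\tau\le k-2$.

\begin{Theorem}\label{main}
The rank $r$ of an identity with $k$ terms of degree $d$ over an arbitrary
field satisfies
$$r\le(m+1)\tau+\frac{d}{2^m}\le(m+1)(k-2)+\frac{d}{2^m}$$
for every integer $m\ge0$. Over any field of characteristic $2$, for all
$k\ge3$ and $d\ge1$, the largest rank of an identity with $k$ terms of degree
at most $d$ is equal to
$$\min_{m\ge0}\Bigl((m+1)(k-2)+\Bigl\lfloor\frac{d}{2^m}\Bigr\rfloor\Bigr).$$
\end{Theorem}

\begin{proof}
Take $N$ and $j$ as in Proposition \ref{nucleus}. The configuration $E/N$ is
$\tau$-closed by Proposition \ref{closed}, and it has at most $d-j$ points by
(\ref{directions}). So Lemma \ref{doubling} gives
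$$r\le\tau+j+(m-1)\tau+\frac{d-j+\tau}{2^m}
=(m+1)\tau+\frac{d}{2^m}-(\tau-j)\Bigl(1-\frac1{2^m}\Bigr).$$
Since $j\le\tau$, this proves the first assertion.

For the second one it suffices to attain the bound for one value of $m$. Set
$s=k-2$. If $d\le s$ then Example \ref{example2} attains it for $m=0$. If $d>s$
then choose $m$ with $2^ms\le d<2^{m+1}s$ and set
$c=\lfloor d/2^m\rfloor-s$, so that $0\le c<s$. In Example \ref{example} take
$p=2$, with $c$ of the numbers $m_j$ equal to $m+1$ and the others equal to
$m$. The resulting identity has degree $2^m(s+c)\le d$ and rank
$s(m+2)+c=(m+1)s+\lfloor d/2^m\rfloor$.
\end{proof}

\begin{Corollary}
If $d\ge k-2$ then
$$r\le(k-2)\Bigl(2+\log_2\frac{d}{k-2}\Bigr).$$
In characteristic $p>0$ there is an identity with $k$ terms of degree at most
$d$ and of rank
$$(k-2)\Bigl(2+\Bigl\lfloor\log_p\frac{d}{k-2}\Bigr\rfloor\Bigr).$$
\end{Corollary}

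\begin{proof}
Write $d=2^m(k-2)x$ with $1\le x<2$. Then Theorem \ref{main} gives
$r\le(k-2)(m+1+x)$, and $x\le1+\log_2x$. For the second part use Example
\ref{example} with $s=k-2$ and all $m_j$ equal to
$\lfloor\log_p(d/s)\rfloor$.
\end{proof}

\subsection{Large characteristic}\label{large}

\begin{Theorem}\label{main-p}
Consider an identity of degree $d$, rank $r$ and transcendence degree $\tau$
over a field of characteristic $p>(25\tau)^3$. Set $b=p/(25\tau)^3$. Then
$$r\le16\tau+14\tau\,\lfloor\log_bd\rfloor.$$
\end{Theorem}

\begin{proof}
By Proposition \ref{nucleus} there is a nucleus $N$ with $\dim N\le2\tau$. If
$N=V$ then we are done. Otherwise, $E/N$ is a non-empty $\tau$-closed
configuration with at most $d$ points, and we apply Corollary \ref{closed-p}.
\end{proof}

\begin{Corollary}\label{sharp-p}
Let $R(k,d)$ be the largest rank of an identity with $k$ terms of degree at
most $d$ over a field of characteristic $p>0$.
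\begin{enumerate}
\item If $p>(25k)^3d$ then $R(k,d)\le16(k-2)$.
\item If $p\ge(25k)^6$ and $d\ge k-2$ then
$$(k-2)\max(2,\log_pd)\le R(k,d)\le(k-2)(16+28\log_pd).$$
\end{enumerate}
\end{Corollary}

\begin{proof}
In the first case $b>d$ and in the second one $b\ge\sqrt p$, so the upper
bounds follow from Theorem \ref{main-p}. The lower bound follows from the
previous corollary, since for $p\ge k-2$ we have
$2+\lfloor\log_p(d/(k-2))\rfloor\ge\log_pd$.
\end{proof}

\begin{Remark}
In characteristic zero Proposition \ref{elementary} holds for every $n$, so the
same proof gives $r\le16\tau$. In positive characteristic, the condition that
$p$ be large compared with $k$ enters only through Proposition
\ref{inequality}. Our argument does not decide whether the order of magnitude
in Corollary \ref{sharp-p}(2), with $d$ replaced by $d/(k-2)$, is correct
uniformly in all $p$.
\end{Remark}

\end{document}
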